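\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\title[Mortality and stability for interval maps]{Mortality and stability are undecidable for piecewise affine interval maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}

\begin{abstract}
We consider piecewise affine maps of the real line with rational coefficients. We prove that no algorithm decides whether all orbits of such a map reach the origin, whether they all converge to it, or whether the map is globally asymptotically stable. This holds even for a bounded number of pieces, and settles the case left open by Blondel, Bournez, Koiran, Papadimitriou and Tsitsiklis. We also show that zero topological entropy is undecidable. For the proof we construct an affine interval exchange whose first return maps simulate a counter machine, and in which a given interval wanders exactly when the machine does not halt.
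\end{abstract}
\maketitle

\section{Introduction}

Let $f:\R^d\to\R^d$ be a piecewise affine map with rational coefficients and with $f(0)=0$. The map is called \emph{mortal} if
\[
\text{for every }x\text{ there is }j\text{ with }f^j(x)=0,
\]
and \emph{globally convergent} if
\[
\lim_{j\to\infty}f^j(x)=0\quad\text{for every }x.
\]
The first property expresses the termination of a simple program, and the second is a basic requirement in control theory. As $f$ is given by a finite list of rational numbers, one would like an algorithm which reads this list and tells whether the properties hold.

Questions about all the orbits of a system go back to Hooper's theorem on the immortality of Turing machines \cite{Ho}. The work closest to ours is that of Blondel, Bournez, Koiran, Papadimitriou and Tsitsiklis \cite{BBKPT}. They showed that mortality, global convergence and global asymptotic stability are undecidable for $d\geq2$, and decidable for continuous maps with $d=1$. Undecidability was extended to continuous maps with $d=3$ in \cite{BBKT}, and Koiran \cite{Ko} proved that the entropy is uncomputable for $d=4$. For maps of $\Z^d$, Ben-Amram \cite{BA} showed that mortality is decidable when $d=1$ and undecidable when $d=2$.

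These results leave out the discontinuous maps of the real line. The planar constructions keep two counters in two coordinates, and this is not available in dimension one. Related problems of low dimension have recently been shown to be undecidable: the mortality of sets of $2\times2$ matrices \cite{QSDL}, and reachability for parametric timed automata with two clocks, where Tan and Wang \cite{TW} use induction on interval exchanges to verify multiplications. Both problems ask whether a suitable word or parameter value can be chosen, whereas we have a single deterministic map. For decidability results on individual orbits of interval maps see \cite{GKO}.

In this paper we show that all three problems are undecidable for $d=1$. Our maps come from affine interval exchanges. The computation is carried out by the sequence of first return maps, and its outcome determines whether a certain interval is wandering. The precise statement is in Section 3, after the necessary background on interval maps (Section 2) and on counter machines.

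\section{Piecewise affine maps}

A map $f:\R\to\R$ is \emph{rational piecewise affine} if $\R$ is the union of finitely many disjoint intervals with rational or infinite endpoints, called pieces, on each of which $f$ is affine with rational coefficients. Suppose that $f(0)=0$. We call $f$ \emph{nilpotent} if some iterate is identically zero. We call it \emph{globally asymptotically stable} if it is globally convergent and every neighbourhood of $0$ contains the orbits of all points sufficiently close to $0$.

An \emph{affine interval exchange} is a bijection $T$ of $[0,1)$ which is affine and increasing on each element of a finite partition into intervals $[a,b)$. It is \emph{rational} if the endpoints and coefficients are rational. An interval $H$ is \emph{wandering} if the sets $T^jH$, $j\in\Z$, are pairwise disjoint. For a piecewise increasing map $F$ of $[0,1)$ the topological entropy is
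\[
h(F)=\lim_{j\to\infty}\frac1j\log\ell(F^j),
\]
where $\ell(F^j)$ is the least number of intervals in a partition on whose elements $F^j$ is continuous and monotone.

An affine interval exchange without periodic points can have wandering intervals. This was found by Levitt \cite{Le} and studied in \cite{CG,BrHM,MMY}. In the latter papers one blows up an orbit of a given interval exchange, so the lengths arise as sums of infinite series. We need them to be rational, and will therefore write down all the first return maps exactly. That a rational map can be renormalised exactly for ever was observed by Belk, Hyde and Moore \cite{BHM}, who found a circle homeomorphism with periodic renormalisations. To obtain rational slopes we will use the following theorem of Graham \cite{Gr}.

\begin{prop}\label{graham}
For every positive rational $q$, every sufficiently large integer is a sum of distinct positive integers whose reciprocals add up to $q$.
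\end{prop}

\section{Counter machines and decidability}

A \emph{counter machine} has finitely many states and finitely many counters, which hold nonnegative integers. In one step it increases a counter by one, or it tests a counter for zero and decreases it by one if it is not zero. The next state depends on the present state and on the result of the test. In the halting state nothing changes. On input $n$ the first counter starts at $n$ and the others at $0$. We need a machine whose counters grow slowly.

\begin{lem}\label{machine}
There is a counter machine for which it is undecidable whether it halts on input $n$, which never halts in its first five steps, and whose counters after $m$ steps are at most $n+1+\sqrt{2m}$.
\end{lem}
\begin{proof}
Take a universal counter machine \cite{Mi}. Add a spare counter and begin with six tests of it. After each increment of the original machine, move the content of the counter concerned to the spare counter and back. Before any counter reaches $n+j$, the values $n+1,\dots,n+j-1$ have all been moved in this way, which takes at least $j(j-1)/2$ steps.
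\end{proof}

This machine is fixed for the rest of the paper.

\subsection{The main result}

\begin{thm}\label{main}
There is an integer $K$ such that the following hold.
\begin{enumerate}
\item From $n$ one can compute a rational affine interval exchange $T$, with at most $K$ intervals and no periodic points, and a nondegenerate interval $H\subset[0,1)$ with rational endpoints. If the machine does not halt on $n$, then $H$ is wandering. If it halts, then $\bigcup_{j=0}^{N-1}T^{-j}H=[0,1)$ for some $N$.
\item Mortality, nilpotence, global convergence and global asymptotic stability are undecidable for rational piecewise affine maps of $\R$ with at most $K$ pieces. The same is true for the restrictions of these maps to $\Q$.
\item It is undecidable whether a rational piecewise affine map of $[0,1)$, with positive slopes and at most $K$ pieces, has zero topological entropy.
\end{enumerate}
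\end{thm}

The constant $K$ is very large, and we obtain nothing for maps with few pieces.

In Section 4 we describe a class of interval exchanges whose first return maps are given by a subtractive algorithm. Section 5 encodes the run of the machine in sequences which obey such an algorithm, and Section 6 assembles these sequences into one interval exchange. Part 1 of the theorem is proved in Section 7 and the other parts in Section 8. Section 9 contains some examples.

\section{Networks of curves}

\subsection{Preparation -- diagrams}

A \emph{diagram} is a finite directed graph in which every vertex, called a \emph{crossing}, has two incoming and two outgoing edges, paired into two \emph{strands}. The strands join up into closed \emph{curves}, and we require the two strands at a crossing to lie on different curves. Each edge has a positive rational \emph{width}. At a crossing each of the four ends has a positive rational \emph{scale}, by which the coordinate on the edge is multiplied. If $p,p'$ are the scaled incoming widths of the two strands and $q,q'$ their scaled outgoing widths, we require $p+p'=q+q'$.

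The points of an edge of width $z$ are the one-sided numbers $\xi+0$ with $0\leq\xi<z$ and $\xi-0$ with $0<\xi\leq z$. Thus a point is always strictly larger or strictly smaller than a given real number, and a reflection changes its side. Let $\Omega$ be the set of points of all edges.

The map $T:\Omega\to\Omega$ takes a point through the next crossing, as follows. In scaled coordinates, let $\xi$ be the point and $q'$ the outgoing width of the other strand. If $\xi>q'$, the point continues on its own strand at $\xi-q'$. If $\xi<q'$, it continues on the other strand at $q'-\xi$.

This is a bijection. Indeed, the images of the two incoming edges under $\xi\mapsto\xi-q'$ and $\xi\mapsto q-\xi$ tile the interval $(-q',q)$, whose positive and negative parts represent the two outgoing edges. Parametrising $\xi+0$ by $\xi$ and $\xi-0$ by $z-\xi$ turns each edge into two copies of $[0,z)$, and makes all slopes of $T$ positive. So, after laying these intervals side by side and rescaling, $T$ is a rational affine interval exchange.

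A \emph{move} replaces a diagram by one on the same graph whose map is the first return map of $T$ to a set $\Omega'\subset\Omega$, each new edge being a linear copy of an initial part of the old one. We require the return times to be bounded and every point of $\Omega$ to lie on a \emph{return segment} $x,Tx,\dots,T^{r-1}x$, where $x\in\Omega'$ and $r$ is its return time. The point $x$ is the \emph{ancestor} of the points of this segment.

Our first move is the Dehn twist of Penner's construction \cite{Pe}, written as an induction in the manner of Rauzy \cite{Ra}.

\begin{lem}\label{fire}
Let a curve have scale $1$ at all its ends, and let $D$ be the sum of the scaled incoming widths of the strands which cross it. If all its edges are wider than $D$, then subtracting $D$ from their widths is a move. A return segment starting on the incoming edge of a crossing strand passes once through every edge of the curve. All other return segments are single points.
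\end{lem}
\begin{proof}
Number the crossings of the curve cyclically. Let $z_i$ be the width of the edge after crossing $i$, and let $p_i,q_i$ be the scaled incoming and outgoing widths of the other strand. Then $z_{i-1}-q_i=z_i-p_i$. Call $z_i-\xi$ the \emph{depth} of a point $\xi$. We remove the points of the curve of depth less than $D$.

A point which stays on the curve at crossing $i$ has its depth increased by $p_i$. Hence the remaining points of the curve return at once, and they follow the same rule in both diagrams. A point $\xi<p_i$ of the other strand enters the curve at depth $\xi$. It then goes once round the curve at depths
\begin{equation}\label{depth}
\xi,\quad \xi+p_{i+1},\quad \xi+p_{i+1}+p_{i+2},\quad\dots,
\end{equation}
all less than $D$. These paths cover the removed set exactly. Back at crossing $i$, the point continues on the curve at $z_i-D-\xi$ if this is positive, and on the other strand at $\xi-(z_i-D)$ otherwise. This is the rule of the new diagram.
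\end{proof}

We call this move \emph{firing} the curve. It does not change $D$, so it can be repeated as long as the widths stay positive.

\subsection{Networks and bulges}

We use only the following diagrams, which we call \emph{networks}. Start with finitely many curves, each having a single width on all its edges. A crossing of curves of widths $z,z'$ has scale $1$ on the first strand and some scale $w$ on the second. We then say that the first curve \emph{sees} the second with \emph{weight} $w$, or that it sees the amount $wz'$. Multiplying all four scales by $1/w$ does not change $T$, and the second curve sees $z/w$. The cyclic order of the crossings on a curve is arbitrary.

Some curves carry, in addition, one \emph{bulge}. A bulge of size $x>0$ on a curve $U$ of width $z$ consists of three consecutive crossings:
\begin{itemize}
\item a crossing with a one-edge loop of width $x$, whose incoming end has scale $2$;
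\item a \emph{special} crossing with another curve $U'$;
\item a crossing with a one-edge loop of width $2x$, whose incoming end has scale $1/2$.
\end{itemize}
The other scales at the loops are $1$. The two edges of $U$ inside the bulge have width $z+x$, so all three crossings are balanced. If the special crossing has weight $\omega$, then $U'$ sees $\omega(z+x)$ and $U$ sees the width of $U'$ divided by $\omega$. At the two loops $U$ sees $3x$ in total. The loops are never fired. Firing any other curve subtracts from its width the sum of all that it sees.

The second move, \emph{shrinking} the bulge, allows weights to grow.

\begin{lem}\label{shrink}
If $x>z$, then replacing $x$ by $x'=(x-z)/2$ and $\omega$ by $2\omega$ is a move. A return segment starting on an edge of $U$ which ends at one of the loops passes through that loop. All other return segments are single points.
\end{lem}
\begin{proof}
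In both loops keep only the points below $2x'$.

A point $\xi<z$ of $U$ enters the first loop at $x-\xi$, and these points fill the removed part. Describe the result of passing the crossing by a signed number, positive on the loop and negative on $U$. A point $\eta$ of the loop gives $2\eta-(z+x)=2(\eta-z-x')$. In particular $\xi$ returns as $2(x'-\xi)$. After halving the coordinates on this loop and inside the bulge, these are the rules for a bulge of size $x'$.

A point $\xi<z+x$ enters the second loop at $2x-\xi$, and again these points fill the removed part. A point $\eta$ of this loop gives $\eta/2-z$, so $\xi$ returns as $2x'-\xi/2$. As $\xi/2$ is the new coordinate inside the bulge, these are also the rules for size $x'$. Finally, halving that coordinate doubles $\omega$.
\end{proof}

\section{Encoding the computation}

\subsection{Pulses}

All sequences below depend on the input $n$ and on two positive integers $\tau$ and $L$, to be chosen at the end. A \emph{constant} is a number independent of $n,\tau,L$ and of the index. \emph{All linear combinations have constant rational coefficients.} This convention is what will allow us to choose $\tau$ last but one and $L$ last. Put
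\[
M=4\tau,\qquad t_k=2^kL,\qquad c_0=1,\qquad c_k=c_{k-1}/t_k.
\]
We will often use the identity
\begin{equation}\label{shift}
t_kc_{k+d}=2^{-d}c_{k+d-1}.
\end{equation}
A sequence $(a_m)$ is \emph{tame} if $|a_m|\leq M^{C(n+1+\sqrt m)}$ for a constant $C$. A sequence $(e_k)$ is \emph{small} if $(e_k/c_{k+1})$ is tame.

Represent the configuration of the machine after $m$ steps by the indicators of its states and by the numbers $x=M^j$, where $j$ runs over the counter values. Then $x\equiv0$ or $1\pmod M$. Increasing and decreasing a counter give $Mx$ and $\fl{x/M}$, and $x-M\fl{x/M}$ is the indicator of $j=0$. The next configuration is given by integer polynomials in these quantities and the state indicators.

Evaluating the polynomials one operation at a time, we obtain integer sequences $a^1=1,a^2,\dots,a^\nu$, each $a^r$ with $r>1$ being of one of three types:
\begin{itemize}
\item[(a)] $a^r_m=a^{p}_{m-1}$ for all $m\geq1$, for some $p\leq\nu$;
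\item[(b)] $a^r$ is a linear combination of $a^1,\dots,a^{r-1}$;
\item[(c)] $a^r=\fl{a^pa'}$, where $p<r$, $a'\in\{a^1,\dots,a^{r-1},M,1/M\}$, and the fractional parts of $a^pa'$ lie in $\{0,1/M\}$.
\end{itemize}
They are tame by Lemma \ref{machine}. One of them is the indicator $h_m$ of the halting state.

Set $P=20\nu+20$, $\delta=2P$ and $k_0=5P$. One step of the machine will take $P$ units of the time $k$, and sequences indexed by $k$ are considered for $k\geq k_0$. The \emph{pulse} of a sequence $a$ with \emph{phase} $i$ and \emph{level} $d$ is
\[
[a,i,d]_k=\begin{cases}a_mc_{k+d}&\text{if }k=mP+i,\\0&\text{if }k\not\equiv i\pmod P.\end{cases}
\]
Pulses of the sequence $1$ are called \emph{periodic}. Pulses of tame sequences with level at least $1$ are small. Writing $(\Delta e)_k=e_k-e_{k+1}$, we have
\begin{equation}\label{delta}
\Delta[a,i,d]=[a,i,d]-[a,i-1,d+1].
\end{equation}

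The outcome of the computation is recorded by
\[
A_k=3-2h_{\fl{k/P}-2}.
\]
We have $A_{k_0}=3$. If the machine halts, $A_k$ drops to $1$ and stays there; otherwise it is always $3$. Let $\mathcal A\cong\Q^4$ be the space of functions on the four possible values of $(A_{k-1},A_k,A_{k+1})$. We regard $g\in\mathcal A$ as a sequence $(g_k)$, and call it \emph{positive} if its four values are positive.

\subsection{Registers}

A \emph{register} consists of a positive $g\in\mathcal A$ and rational sequences $e,u,v,y$ such that, for $k>k_0$,
\begin{align}
y_{k-1}-y_k&=u_k(c_k+e_k),\label{reg1}\\
(gc+v)_{k-1}-(gc+v)_k&=g_{k-1}t_k(c_k+e_k).\label{reg2}
\end{align}
We also require that:
\begin{itemize}
\item $e$ and $v$ are small;
\item $y_k-\varepsilon_kc_k/M$ is small for some $\varepsilon_k\in\{0,1\}$;
\item each $u_k$ is either $t_k/M$ or the $k$th term of a fixed tame integer sequence.
\end{itemize}
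We call $y$ the \emph{output}. A register will be realised by two curves. Their widths, and the numbers of times they are fired, will be
\begin{equation}\label{twins}
z^\pm_k=g_kc_k+v_k\pm\tau y_k,\qquad \mu_k^\pm=g_{k-1}t_k/\tau\pm u_k.
\end{equation}
By \eqref{reg1} and \eqref{reg2},
\begin{equation}\label{twinfire}
z^\pm_{k-1}-z^\pm_k=\mu^\pm_k\,\tau(c_k+e_k).
\end{equation}

Both curves must therefore see $\tau(c+e)$, and this amount has to be produced from the outputs of the registers. The following notion makes this precise. For a space $V$ of sequences, let $W(V)$ be the space of small sequences $e$ with $\Delta e\in V$. A register is \emph{supplied by} $V$ if $v\in V$ and $e$ is the sum of an element of $W(V)$ and a combination of periodic pulses of level $\delta$.

\begin{lem}\label{gate}
Let $a,a'$ be tame, with the fractional parts of $a$ in $\{0,1/M\}$. Suppose that $2\leq d\leq4$, or that $a'=1$ and $1\leq d\leq\delta$. For $0\leq i\leq 4P$ there are two registers with $g=1$ whose outputs differ by $[\fl aa',i,d]$. They are supplied by every space which contains
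\begin{itemize}
\item the periodic pulses of levels $1,\dots,\delta$;
\item the pulses of $a$ of phases $i-6,\dots,i-4$ and levels $2,3,4$;
\item the pulses of $a'$ of phases $i-6,\dots,i+1$ and levels $1,\dots,10$.
\end{itemize}
\end{lem}
\begin{proof}
For each $m$ write $j=mP+i$, $\alpha=\fl{a_m}$, $\beta=a_m-\alpha$ and $c_*=c_{j-4+P}$, and put
\[
\begin{array}{c|c|c|l}
k&u_k&e_k&y_k\\\hline
j-4&1&-c_*-a_mc_{j-2}&c_*+a_mc_{j-2}\\
j-3&0&0&c_*+a_mc_{j-2}\\
j-2&\alpha&-c_j-c_{j+1}&c_*+\beta c_{j-2}+\alpha(c_j+c_{j+1})\\
j-1&\beta t_k&0&c_*+\alpha(c_j+c_{j+1})\\
j&\alpha&-a'_mc_{j+d}&c_*+\alpha c_{j+1}+\alpha a'_mc_{j+d}\\
j+1&\alpha&a'_mc_{j+d}&c_*
\end{array}
\]
If $d=1$, so that $a'=1$, use $u_k=2\alpha$ and $e_k=0$ in the last row instead. For $j+2\leq k\leq j-5+P$ put $u_k=0$ and $y_k=c_*$. At these times also put $e_k=0$, except at the \emph{free} times $k\equiv i-5\pmod P$, where $e_k$ is still to be chosen. Since $y_{j-5}=c_{j-4}$, equation \eqref{reg1} holds row by row. The second register is given by the displayed table with $a'$ replaced by $0$. The two outputs differ only at the times $j$, by $\alpha a'_mc_{j+d}$.

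It remains to satisfy \eqref{reg2}. With $\hat e_k=e_k+2c_{k+1}$ it reads
\[
v_{k-1}-v_k=t_k\hat e_k.
\]
Start with $v=0$, and with $\hat e=0$ at the free times. Consider each term $\lambda c_{k+l}$ of $\hat e_k$ at a time $k$ between two consecutive free times $f<k<f+P$. Here $1\leq l\leq\delta$. Let $w=t_k\lambda c_{k+l}=2^{-l}\lambda c_{k+l-1}$.

If $l<P$, add $w$ to $v_f,\dots,v_{k-1}$ and add $-w/t_f$ to $\hat e_f$. If $l\geq P$, add $-w$ to $v_k,\dots,v_{f+P-1}$ and add $-w/t_{f+P}$ to $\hat e_{f+P}$. After this has been done for all terms, the equation holds at all times. By \eqref{shift} the added terms are constant multiples of pulses with the same coefficient $\lambda$. Their levels lie in $[l,l+k-f]$ in the first case and in $[1,l-1]$ in the second, hence always in $[1,\delta]$. The second case occurs only for periodic pulses.

The sequence $a$ now occurs in $e$ and $v$ at phases $i-5,i-4$ with levels $2,3$. When $2\leq d\leq4$, the sequence $a'$ occurs at phases $i-5,\dots,i+1$ with levels $d-1,\dots,d+5$. All other terms are periodic. The last assertion follows from \eqref{delta}.
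\end{proof}

\begin{prop}\label{registers}
There is a finite family of registers with $g=1$, all supplied by the span $V$ of their outputs. The space $V$ contains the periodic pulses of levels $1,\dots,\delta$, and all sequences $\varphi(A_{k-2},\dots,A_{k+2})c_{k+d}$, where $1\leq d\leq10$ and $\varphi$ has constant rational values.
\end{prop}
\begin{proof}
Take the registers of Lemma \ref{gate} for the following data. The third row is used for every $r$, and the last two for every $a^r=\fl{a^pa'}$ of type (c).
\[
\begin{array}{c|c|c}
\text{sequences}&\text{phases}&\text{levels}\\\hline
(1,1)&0\leq i<P&1\leq d\leq\delta\\
(M,1)&0\leq i<P&1\leq d\leq10\\
(a^r,1)&20r+6\leq i\leq4P&1\leq d\leq10\\
(a^p,a')&20r-6\leq i\leq20r+1&2\leq d\leq4\\
(a^pa',1)&20r\leq i\leq20r+5&1\leq d\leq10
\end{array}
\]
In addition, let $v$ be zero or a periodic pulse of level between $1$ and $10$. Define $e$ by \eqref{reg2} with $g=1$, and put $u_k=t_k/M$ and $y=(c+v)/M$. This is a register, and $e$ is a combination of periodic pulses of levels $1,\dots,11$. We include all these registers as well.

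Taking differences of outputs, we see that $V$ contains the periodic pulses of levels $1,\dots,\delta$, the pulses of $M$ and of $1/M$ of levels $1,\dots,10$, and the pulses of $a^pa'$ listed in the fourth row. We claim that
\begin{equation}\label{known}
[a^r,i,d]\in V\quad\text{for }20r\leq i\leq4P,\ 1\leq d\leq10.
\end{equation}
For $r=1$ this is clear, and for $i\geq20r+6$ it is the third row. Let $20r\leq i\leq20r+5$. For type (c) use the last row. For type (b) use the third row for the earlier sequences. For type (a) we have $[a^r,i,d]=[a^p,i+P,d]$, which is again covered by the third row.

Together with \eqref{known}, these pulses include all those which Lemma \ref{gate} requires for each row. So all the registers are supplied by $V$.

Finally, for $|j|\leq2$ the sequence $A_{k+j}c_{k+d}$ is a combination of periodic pulses and of pulses of $h$ with phases $2P-j,\dots,3P-j-1$. It lies in $V$ by \eqref{known}. As $A$ is monotone, the possible values of $(A_{k-2},\dots,A_{k+2})$ are six affinely independent vectors, and every function on them is affine.
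\end{proof}

From now on $V$ is this space and $W=W(V)$.

\section{Construction of the network}

We will construct a network which passes from its state at time $k-1$ to its state at time $k$, for every $k>k_0$, by the following \emph{round} of moves. The curves named here are defined below.
\begin{enumerate}
\item Fire $R$, $R'$ and each relay once.
\item Fire $J$ and each $U_\alpha$ once.
\item Shrink all bulges.
\item Fire each $U'_\alpha$ once, and fire $J'$ exactly $A_{k-1}/A_k$ times.
\item Fire the two curves of each register $\mu^\pm_k$ times.
\end{enumerate}
Curves in the same line will not cross each other. A curve thus sees the new widths of the curves in earlier lines and the old widths of those in later lines. We first solve the equations for the widths, and check positivity at the end.

Every bulge will join a pair of curves $U,U'$ described by two sequences $X,Y$ and a constant $\gamma$. At time $k$, the curve $U$ has width $X_k-2X_{k+1}$ and a bulge of size $X_{k+1}$, the curve $U'$ has width $Y_k$, and the special weight is $\gamma t_k$. This agrees with Lemma \ref{shrink}, since in round $k$ the size $X_k$ is replaced by
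\[
\tfrac12\big(X_k-(X_k-2X_{k+1})\big)=X_{k+1}.
\]
Suppose that $U'$ is fired $\mu$ times in round $k$. Taking away what is seen at the loops and the special crossing, we find that at their other crossings $U$ and $U'$ must see, respectively,
\begin{align}
&X_{k-1}-6X_k+2X_{k+1}-2Y_{k-1}/(\gamma t_k),\label{needU}\\
&(Y_{k-1}-Y_k)/\mu-\gamma t_k(X_k-X_{k+1}).\label{needU'}
\end{align}

The curves $U_\alpha$, $U'_\alpha$, $R$, $R'$ and the relays are called \emph{slow}. Each slow curve will cross each register curve. The \emph{deficit} $\Phi_{k-1}$ of a slow curve is the amount which it must see at these crossings in round $k$. We will arrange that each deficit has the form
\begin{equation}\label{deficit}
\Phi\in gc+V,\qquad g\in\mathcal A\text{ positive}.
\end{equation}
We refer to $g$ as the leading coefficient.

\subsection{The deepest level}

Registers need periodic pulses of level $\delta$. The differences of these pulses involve level $\delta+1$, which Proposition \ref{registers} does not provide. We cancel this level by means of bulges.

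Let $B$ be a large constant, chosen below. For $\alpha=(r,\pm)$ with $r\in\Z/P\Z$, put $\zeta_k^\alpha=\pm B$ if $k\equiv r\pmod P$ and $\zeta^\alpha_k=0$ otherwise. Take a pair $U_\alpha,U'_\alpha$ with
\[
\gamma=\tfrac12,\qquad X^\alpha_k=c_k+2^{\delta+1}\zeta^\alpha_{k-2}c_{k+\delta-1},\qquad Y^\alpha_k=c_k+\zeta_k^\alpha c_{k+\delta}.
\]
For all $\alpha,\beta$ add a crossing at which $U'_\alpha$ sees $U_\beta$ with weight $w_{\alpha\beta}$. For $\alpha=(r,\sigma)$ we take $w_{\alpha\beta}=4P+2^{-\delta-2}$ if $\beta=(r-1,\sigma)$, and $w_{\alpha\beta}=4P$ otherwise. Since $\sum_\beta\zeta^\beta=0$, we have
\begin{equation}\label{eigen}
2^{\delta+2}\sum_\beta w_{\alpha\beta}\zeta^\beta_{k-1}=\zeta_k^\alpha.
\end{equation}
By \eqref{needU} and \eqref{needU'}, the deficits $\Phi_{k-1}$ of $U_\alpha$ and $U'_\alpha$ are
\begin{align*}
&X^\alpha_{k-1}-6X^\alpha_k+2X^\alpha_{k+1}-4Y^\alpha_{k-1}/t_k-\sum_\beta Y^\beta_{k-1}/w_{\beta\alpha},\\
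&Y^\alpha_{k-1}-Y^\alpha_k-\tfrac12t_k(X^\alpha_k-X^\alpha_{k+1})-\sum_\beta w_{\alpha\beta}(X^\beta_k-2X^\beta_{k+1}).
\end{align*}
By \eqref{shift}, both are sums of $c_{k-1},\dots,c_{k+\delta}$ with $P$-periodic coefficients. The coefficient of $c_{k+\delta}$ in the first is $(2^{\delta+2}-4\cdot2^\delta)\zeta^\alpha_{k-1}=0$, and in the second it vanishes by \eqref{eigen}. The coefficients of $c_{k-1}$ are $1-\sum_\beta1/w_{\beta\alpha}\geq1/2$ and $1/2$. So \eqref{deficit} holds, with leading coefficients independent of $B$.

\subsection{The curves which carry $H$}

Take one more pair $J,J'$, with
\begin{equation}\label{J}
\gamma=1,\qquad X_k=A_k(c_k+30c_{k+1}),\qquad Y_k=A_k(c_k+20c_{k+1}).
\end{equation}
Add three crossings of weight $1$: of $J$ with $J'$, of $J$ with a new curve $R$, and of $J'$ with a new curve $R'$. There are no further crossings on $J$ or $J'$. By \eqref{needU} and \eqref{needU'}, the equations for $J$ and $J'$ hold if the new curves have widths
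\begin{align*}
R_k&=X_{k-1}-6X_k+2X_{k+1}-2Y_{k-1}/t_k-Y_{k-1},\\
R'_k&=\frac{A_k}{A_{k-1}}(Y_{k-1}-Y_k)-t_k(X_k-X_{k+1})-(X_k-2X_{k+1}).
\end{align*}
In both expressions $c_{k-1}$ cancels, leaving a sum of $c_k,c_{k+1},c_{k+2}$ with coefficients in $\mathcal A$. As $A$ is nonincreasing, the coefficients of $c_k$ satisfy
\[
8A_{k-1}-6A_k\geq2A_k,\qquad 4A_k-\frac{A_k^2}{A_{k-1}}+\frac{A_{k+1}}2\geq3A_k.
\]
The deficits $\Phi_k$ of $R$ and $R'$ are
\[
R_k-R_{k+1}-(X_k-2X_{k+1})\qquad\text{and}\qquad R'_k-R'_{k+1}-Y_k.
\]
Their leading coefficients are at least $A_k$, and the other terms lie in $V$ by Proposition \ref{registers}. So \eqref{deficit} holds again.

\subsection{Relays}

Choose a basis of $\mathcal A$ consisting of positive functions close to the coordinate vectors, and let $\mathcal C$ be the open cone of their combinations with positive coefficients. We choose the basis so that $\mathcal C$ contains $1$ and the leading coefficients of all the deficits found so far.

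For each of the four basis functions $g$ add the register
\[
u=v=y=0,\qquad e_k=-2(g_k/g_{k-1})c_{k+1}.
\]
It is supplied by $V$, by Proposition \ref{registers}. Let $\mathcal R$ be the resulting family of all registers, and mark the data of $b\in\mathcal R$ by a superscript. Every element of $\mathcal C$ is a combination of all the $g^b$ with positive coefficients: give the old registers sufficiently small coefficients, and use the basis for the rest.

Let $\mathcal S_0$ consist of $R$, $R'$ and all the $U_\alpha,U'_\alpha$. Write $z^s$ for the sequence of widths of a slow curve $s$, and let $g^*\in\mathcal A$ be the sum over $s\in\mathcal S_0$ of the coefficients of $c_k$ in $z_k^s$. Fix a rational $\eta>0$ with $1-\eta g^*\in\mathcal C$. Neither $g^*$ nor $\eta$ depends on $B$.

For $b\in\mathcal R$ there are constants $\lambda^b_r$ such that $e^b-\sum_r\lambda^b_r[1,r,\delta]\in W$. Put
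\[
q(b,U'_{(r,\pm)})=\eta\pm\lambda_r^b/(2B),
\]
and $q(b,s)=\eta$ for the other $s\in\mathcal S_0$. Fix $B$ so large that all these numbers are positive. The periodic pulses of level $\delta$ cancel in
\[
G^b:=c+e^b-\sum_{s\in\mathcal S_0}q(b,s)z^s,
\]
and so $G^b\in(1-\eta g^*)c+W$.

For each $b$ introduce a curve, called a \emph{relay}, which crosses only register curves and has widths
\[
Z^b=G^b-\frac1{2|\mathcal R|}\sum_{b'}G^{b'}\ \in\ \tfrac12(1-\eta g^*)c+W.
\]
Its deficit is $\Delta Z^b$. By the definition of $W$ and Proposition \ref{registers}, this has the form \eqref{deficit} with leading coefficient in $\mathcal C$. Also $G^b=Z^b+|\mathcal R|^{-1}\sum_{b'}Z^{b'}$. Hence there are positive constants $q(b,s)$, now defined for all slow curves $s$, such that
\begin{equation}\label{row}
c+e^b=\sum_sq(b,s)z^s.
\end{equation}

In the other direction, write the leading coefficient of the deficit $\Phi^s$ as $\sum_b\rho(s,b)g^b$ with positive constants $\rho(s,b)$. Then $\Phi^s-\sum_b\rho(s,b)(g^bc+v^b)$ lies in $V$, so it equals $\sum_b\rho'(s,b)y^b$ for some constants $\rho'(s,b)$. By \eqref{twins},
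\begin{equation}\label{column}
\Phi^s=\sum_{b,\pm}\frac12\Big(\rho(s,b)\pm\frac{\rho'(s,b)}\tau\Big)z^{b,\pm}.
\end{equation}

\subsection{Choice of the parameters}

\begin{prop}\label{network}
From $n$ one can compute a connected network, on a graph independent of $n$, on which all the rounds $k>k_0$ can be performed and give the widths described above.
\end{prop}
\begin{proof}
Consider a slow curve $s$ and a register curve $(b,\pm)$, and drop the arguments of $q,\rho,\rho'$. By \eqref{twinfire}, \eqref{row} and \eqref{column}, all remaining equations hold if the register curve sees $s$ at several crossings whose weights $w_i$ satisfy
\[
\sum_iw_i=\tau q,\qquad\sum_i\frac1{w_i}=\frac12\Big(\rho\pm\frac{\rho'}\tau\Big).
\]
Let $l$ be a common denominator of $\rho/2$ and $\rho'/2$. The numbers $q,\rho,\rho',l$ do not depend on $\tau$, and $\rho>0$. So for all large $\tau$, Proposition \ref{graham} gives positive integers $p_i$ with
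\[
\sum_ip_i=l(\tau\rho\pm\rho')/2,\qquad\sum_i1/p_i=q/l.
\]
The weights $w_i=l\tau/p_i$ are as required. Fix one $\tau$ which works for all pairs of curves, and insert these crossings outside the bulges. This fixes the graph, which is connected, and all weights other than the special ones.

It remains to choose $L$. As $M$ is now fixed, $M^{C\sqrt k}2^{-k}$ is bounded for every $C$. Take $L=L_0M^{C_0n}$, where $C_0$ and $L_0$ are large integers independent of $n$. Then the finitely many tame sequences in use are uniformly as small as we wish compared with $t_k$, and the small ones compared with $c_k$.

The width of each slow curve and of $J,J'$, and each sequence $X$, is $gc$ plus a small sequence, with $g$ positive. For a register with $g=1$ there is in addition a term of modulus at most $\tau c_k/M=c_k/4$, and the other four registers have width $gc$. So all widths and bulge sizes are positive, and the hypotheses of Lemmas \ref{fire} and \ref{shrink} hold at every move. Similarly $\mu_k^\pm>0$. These numbers are integers if $L_0$ is divisible by $M$ times the denominators of all the $g^b$.

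The widths and special weights at time $k_0$ are given by fixed formulas in $L$ and in a bounded number of initial configurations of the machine. They can therefore be computed from $n$.
\end{proof}

\section{The orbit of the interval $H$}

Let $T:\Omega\to\Omega$ be the map of this network at time $k_0$. The moves give a decreasing sequence of subsets of $\Omega$, and after each move we may speak of return segments and ancestors with respect to $T$.

Every edge ends at a crossing, and in each round the other curve at this crossing is fired, or is a loop of a bulge which is shrunk. So all return times increase in each round. A periodic orbit would meet all the subsets with bounded return times. Hence $T$ has no periodic points.

The \emph{relative position} of a point $\xi$ on an edge of width $z$ is $\xi/z$. Choose an edge of $J$ at time $k_0$, and let $H$ be the set of its points with relative position between $1/5$ and $4/5$. In the interval exchange this set consists of two intervals, one for each side. We cut at their endpoints and reorder the pieces so that they form a single interval.

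\begin{lem}\label{track}
If $L_0$ is large enough, the following holds at all stages before $J'$ is fired in a round with $A_k=1$. The ancestor map sends $H$ affinely onto an interval in one edge, and this interval contains all relative positions between $1/4$ and $3/4$. The interval passes from $J$ to $J'$ when $J$ is fired, and back to $J$ when $J'$ is fired.
\end{lem}
\begin{proof}
Suppose that the interval lies on $J$ at the start of round $k$, within relative positions $1/10$ to $9/10$, and that $A_{k-1}=3$. By \eqref{J}, all edges of $J$ have width
\begin{equation}\label{size}
3c_{k-1}\big(1+O(1/t_k)\big),
\end{equation}
with an absolute implied constant. The amount $Y_{k-1}$ which $J$ sees at its crossing of weight $1$ with $J'$ is also of this size. All its other crossings together thus contribute $O(c_{k-1}/t_k)$.

By \eqref{depth}, when $J$ is fired, the whole interval has its ancestors on the edge of $J'$ which enters that crossing. The ancestor map is affine, and sends relative position $\theta$ to $1-\theta+O(1/t_k)$.

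If $A_k=3$, then $J'$ is fired once. Its width $Y_{k-1}$ and the amount $t_k(X_k-X_{k+1})$ which it sees at the special crossing are both of size \eqref{size}. The same argument takes the interval back to an edge of $J$. No other move affects its relative position. As $\sum_k1/t_k\leq2/L$, the errors add up to less than $1/20$ when $L_0$ is large, and the lemma follows by induction.
\end{proof}

\subsection{The machine does not halt}

In this case Lemma \ref{track} applies at all stages. Suppose that $x$ and $T^jx$ both belong to $H$, with $j\geq1$. The ancestor of $T^jx$ moves back along the orbit whenever $J$ is fired. So at some stage it lies more than $j$ steps back, and then $x$ has the same ancestor. The ancestor map is injective on $H$, so $x=T^jx$. This is impossible, and thus $H$ is wandering.

\subsection{The machine halts}

Call an edge, at some stage, \emph{captured} if the forward $T$-orbits of all its points meet $H$ within a bounded time. A captured edge stays captured at later stages.

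Let $k$ be the round with $A_{k-1}=3$ and $A_k=1$. After $J$ is fired, the ancestors of $H$ cover the middle half of an edge of $J'$, by Lemma \ref{track}. Then $J'$ is fired three times, each firing removing
\[
D=\tfrac13(Y_{k-1}-Y_k)=\tfrac13Y_{k-1}\big(1+O(1/t_k)\big).
\]
For large $L_0$, the part removed by the second firing lies within that middle half. By Lemma \ref{fire}, the incoming edges of all strands which cross $J'$ are therefore captured.

Now suppose that some curve has a captured edge. When it is next fired (or, for a loop, when its bulge is next shrunk), the incoming edges of all strands which cross it become captured, by Lemmas \ref{fire} and \ref{shrink}. The network is connected, so after finitely many rounds every curve has a captured edge. After one more round every edge is captured. Every point of $\Omega$ reaches the edges of that stage in bounded time, and so it reaches $H$ in bounded time. This completes the proof of part 1 of Theorem \ref{main}.

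\section{Mortality, stability and entropy}

We now deduce parts 2 and 3. The maps below have at most four more pieces than $T$, and we enlarge $K$ accordingly.

\begin{prop}\label{mortal}
Let $f(x)=1+T(x-1)$ if $x-1\in[0,1)\setminus H$, and $f(x)=0$ otherwise. If the machine halts, then $f$ is nilpotent and globally asymptotically stable. If it does not halt, there is a rational point whose orbit stays in $[1,2)$.
\end{prop}
\begin{proof}
In the first case $f^N=0$, and $f$ vanishes near $0$. In the second case no point of $TH$ ever enters $H$, so every point of $1+TH$ stays in $[1,2)$. This set contains an interval.
\end{proof}

Each of the four properties in part 2 thus holds for $f$, on $\R$ or on $\Q$, exactly when the machine halts.

\begin{prop}
Write $H=[a,a+l)$. Let $S(x)=a+(2(x-a)\bmod l)$ on $H$, let $S(x)=x$ elsewhere, and put $F=T\circ S$. Then $h(F)>0$ if and only if the machine halts.
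\end{prop}
\begin{proof}
Points of $TH$ have two preimages under $F$, both in $H$, and all other points have one.

If $H$ is wandering, an orbit of $F$ visits $H$ at most once. Hence a point has at most two preimages under any iterate of $F$. The map $F^j$ is continuous and increasing between consecutive preimages, of order less than $j$, of the endpoints of the pieces. So $\ell(F^j)=O(j)$ and $h(F)=0$.

If the machine halts, then $\bigcup_{j=1}^NT^jH=[0,1)$, so every point has at least two preimages under $F^N$. Therefore $\ell(F^{Nj})\geq2^j$ and $h(F)\geq(\log2)/N$.
\end{proof}

This finishes the proof of Theorem \ref{main}.

\section{Examples}

Consider the program
\[
\texttt{while }x\in[0,1)\setminus H\texttt{ do }x:=T(x).
\]
It has a single real or rational variable, it uses only affine assignments and comparisons with constants, and its update is injective. By part 1 of Theorem \ref{main}, termination from all initial values is undecidable for such programs. So is termination from Lebesgue almost all initial values, because in the non-halting case the program runs for ever on $TH$.

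Next take an input on which the machine does not halt. The map $f$ of Proposition \ref{mortal} is then not mortal, although $0$ is its only periodic point. Thus the failure of mortality need not be witnessed by a periodic orbit, even in dimension one and with rational coefficients.

Finally, define a map of the plane by $(x,y)\mapsto(yf(x/y),y)$ if $y>0$ and $f(x/y)\neq0$, and by $(x,y)\mapsto(0,0)$ otherwise. It is linear on each of a bounded number of cones with apex at the origin. If the machine halts, this map is nilpotent and increases norms by at most a bounded factor, so it is globally asymptotically stable. Otherwise some orbit stays on the line $y=1$. Hence stability in the plane remains undecidable when the maps are required to be positively homogeneous.

\end{document}
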